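\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
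\newcommand{\oK}{\overline{K}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title{Quantum ergodicity for the Anderson model on arbitrary expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that purely absolutely continuous spectrum implies quantum ergodicity for the Anderson model on any locally convergent sequence of expanders of bounded degree. The limit need not be a tree, the disorder need not be weak, and no bound on the Green function is assumed. The single-site law can be anything but a point mass. If its support has at least three points, we also obtain quantum mixing. When the limit is a tree of minimal degree at least three, quantum ergodicity extends to arbitrary deterministic potentials. The proofs rest on a version of Hopf's argument in which wave operators take the place of stable and unstable manifolds.
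\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and discussion}
Adding independent, identically distributed (i.i.d.) random variables to the diagonal of the adjacency matrix $\cA_{\mathbb G}$ of an infinite graph gives the Anderson model $H=\cA_{\mathbb G}+W$. Two notions of delocalization in an energy interval $I$ will concern us:
\begin{itemize}
\item \emph{spectral delocalization:} almost surely, $H$ has purely absolutely continuous (AC) spectrum in $I$;
\item \emph{quantum ergodicity:} on large finite graphs which locally resemble $\mathbb G$, most eigenfunctions with eigenvalue in $I$ are equidistributed.
\end{itemize}
Our purpose is to show that on expanders the first property implies the second.

Spectral delocalization is best understood on the $(q+1)$-regular tree $\T_q$, $q\ge2$. Klein \cite{Klein} proved it at weak disorder in compact subintervals of $(-2\sqrt q,2\sqrt q)$. Aizenman and Warzel \cite{AW} found AC spectrum outside this interval. Drogin and Smart \cite{DS} reached all compact subintervals of $(-q-1,q+1)$ for weak disorder with a regular density, and Aggarwal and Lopatto \cite{AgL} located mobility edges at large degree. Products of $\T_q$ with a finite graph were treated by Klein and Sadel \cite{KS}.

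Quantum ergodicity on large regular graphs is due to Anantharaman and Le Masson \cite{ALM} when $W=0$. Anantharaman and Sabri \cite{AS2} extended it to Schr\"odinger operators on expanders converging to a tree. Their hypothesis \textbf{(Green)} asks that the imaginary part of the Green function of a half-tree have inverse moments of every order, uniformly up to the real axis. It implies purely AC spectrum, and they present their theorem as a version, under additional assumptions, of the principle that AC spectrum should suffice. In \cite{AS1}, which is our starting point, they checked \textbf{(Green)} for the Anderson model on $\T_q$ inside $(-2\sqrt q,2\sqrt q)$, for weak, bounded, H\"older continuous disorder. They asked whether quantum ergodicity holds in the rest of the AC spectrum \cite[Remark 1.4]{AS1}.

If the limit is not a tree, the principle is false in general: McKenzie \cite{McK} constructed expanders whose limit has AC spectrum and whose adjacency matrices are not quantum ergodic. Positive results are known for periodic graphs \cite{MS}, and for Schreier graphs by Bordenave, Letrouit and Sabri \cite{BLS}. The latter also prove a small-scale form of quantum weak mixing. They treat operators coming from a group algebra, so without disorder, and assume Green function bounds together with either strong convergence of the graphs or a restriction on the observables. We show that any amount of i.i.d.\ disorder removes the obstruction.

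All our graphs are deterministic. On random regular graphs much finer results hold when $W=0$ \cite{BHY}; see also \cite{LL}, which studies the Anderson model on these graphs with a different criterion of delocalization.

\subsection{Main results}
Let $G_N$ be connected simple graphs with vertex sets $V_N$, $|V_N|=N\to\infty$, and degrees at most $D$. Given $W_N:V_N\to\R$, put $H_N=\cA_{G_N}+W_N$. We denote by $(\psi_j)_{j=1}^N$ an arbitrary orthonormal eigenbasis of $H_N$, possibly complex, and by $\lambda_j$ the eigenvalues.

In the \emph{Anderson model}, the $W_N(x)$, $x\in V_N$, are i.i.d.\ with a law $\nu$ on $\R$, which incorporates the disorder strength. The potentials for different $N$ may be coupled in any way. We write $\cP$ for their joint law and $\cE$ for the expectation.

We use the following assumptions.

\medskip

\textbf{(CUT)} For each $b\in(0,\frac12)$ there is $c>0$ such that, for large $N$, every $\Lambda\subset V_N$ with $bN\le|\Lambda|\le(1-b)N$ is joined to its complement by at least $cN$ edges.

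\medskip

\textbf{(BS)} $(G_N)$ converges in the Benjamini--Schramm sense to a random rooted graph $(\mathbb G,o)$.

\medskip

Every expander family, bipartite or not, satisfies \textbf{(CUT)}, and \textbf{(BS)} always holds along a subsequence. Let $H$ be the limiting operator; for the Anderson model, $H=\cA_{\mathbb G}+W$ with $W$ i.i.d.\ of law $\nu$. Put $\cG^\gamma=(H-\gamma)^{-1}$, and let $\rho(J)=\IE\la\delta_o,\one_J(H)\delta_o\ra$ be the density of states. We fix a compact interval $I$.

\medskip

\textbf{(AC)} Almost surely, the spectrum of $H$ in $I$ is purely absolutely continuous.

\medskip

Fix $R\ge 0$. An \emph{observable} is a matrix $K_N:V_N\times V_N\to\C$ with $|K_N(x,y)|\le1$, vanishing when $d(x,y)>R$. Its norm is at most $\kappa=\sum_{r=0}^R D^r$. For $\Im\gamma>0$, let $g_N^\gamma=(H_N-\gamma)^{-1}$ and
\[
\la K_N\ra_\gamma=\frac{\Tr(K_N\Im g_N^\gamma)}{\Tr(\Im g_N^\gamma)}\,.
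\]

\begin{thm}\label{t:main}
Consider the Anderson model, where $\nu$ is not a point mass. Assume \emph{\textbf{(CUT)}}, \emph{\textbf{(BS)}} and \emph{\textbf{(AC)}}, and let $(K_N)$ be deterministic observables. Then $\cP$-almost surely, for every choice of eigenbases,
\begin{equation}\label{e:QE}
\lim_{\eta\downarrow0}\limsup_{N\to\infty}\frac1N\sum_{\lambda_j\in I}\big|\la\psi_j,K_N\psi_j\ra-\la K_N\ra_{\lambda_j+i\eta}\big|^2=0\,.
\end{equation}
If $\mathbb G$ is a fixed vertex-transitive graph and $K_N$ is multiplication by a function $a_N$, then
\begin{equation}\label{e:QEa}
\lim_{N\to\infty}\frac1N\sum_{\lambda_j\in I}\big|\la\psi_j,a_N\psi_j\ra-\la a_N\ra\big|^2=0\,,\qquad\text{where }\la a_N\ra=\frac1N\sum_{x\in V_N}a_N(x)\,.
\end{equation}
If $\mathbb G=\T_q$, one may replace $\la K_N\ra_\gamma$ in \eqref{e:QE} by
\begin{equation}\label{e:treeav}
\frac1N\sum_{x,y\in V_N}K_N(x,y)\,\frac{\IE[\Im\cG^\gamma(\tilde x,\tilde y)]}{\IE[\Im\cG^\gamma(o,o)]}\,,
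\end{equation}
where $\tilde x,\tilde y$ are any two vertices of $\T_q$ at distance $d(x,y)$.
\end{thm}

We turn to the off-diagonal matrix elements. They are described by the measure
\[
\sigma_N=\frac1N\sum_{\lambda_j,\lambda_k\in I,\ j\ne k}|\la\psi_j,K_N\psi_k\ra|^2\,\delta_{\lambda_j-\lambda_k}\,,
\]
which has mass at most $\kappa^2$ and is carried by a fixed compact set.

\begin{thm}\label{t:mix}
In the setting of Theorem~\ref{t:main}, suppose that $\supp\nu$ has at least three points. Then $\cP$-almost surely, every weak limit point $\sigma$ of $(\sigma_N)$ satisfies $\int e^{it\theta}\dd\sigma(\theta)\to0$ as $|t|\to\infty$. In particular, for any $\delta_N\to0$,
\begin{equation}\label{e:wm}
\lim_{N\to\infty}\ \sup_{\theta\in\R}\ \frac1N\sum_{\substack{\lambda_j,\lambda_k\in I,\ j\ne k\\ |\lambda_j-\lambda_k-\theta|\le\delta_N}}|\la\psi_j,K_N\psi_k\ra|^2=0\,.
\end{equation}
\end{thm}

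These are the analogues of quantum mixing and weak mixing in the sense of Zelditch \cite{Zel}.

On trees, randomness is not needed for quantum ergodicity. The next result removes \textbf{(Green)} from the main theorems of \cite{AS2}. It also removes the assumptions made there that the potential is bounded, the eigenfunctions are real and the spectral gap is two-sided.

\begin{thm}\label{t:tree}
Let $(G_N,W_N)$ be deterministic and converge in the Benjamini--Schramm sense to a random rooted tree with a potential. Suppose that all degrees of the tree are at least $3$, and that \emph{\textbf{(CUT)}} and \emph{\textbf{(AC)}} hold. Then \eqref{e:QE} holds for all observables and all eigenbases.
\end{thm}

The average in \cite{AS2} is defined with the Green function of the universal cover of $G_N$. For tree limits and fixed $\eta$, it differs from ours by $o(1)$ as $N\to\infty$.

Finally, on the graphs considered in \cite{AS1} we can include singular continuous spectrum and give a necessary and sufficient condition. The assumptions of \cite{AS1} on the $(q+1)$-regular graphs $G_N$ are \textbf{(BST)}, which is \textbf{(BS)} with $\mathbb G=\T_q$, and \textbf{(EXP)}, which says that the norm of $\cA_{G_N}$ on functions of mean zero is at most $(1-\beta)(q+1)$ for a fixed $\beta>0$.

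\begin{thm}\label{t:iff}
Consider the Anderson model, with any law $\nu$, on $(q+1)$-regular graphs satisfying \emph{\textbf{(EXP)}} and \emph{\textbf{(BST)}}. Suppose $\rho(\partial I)=0$. The following are equivalent.
\begin{itemize}
\item[(a)] Almost surely, $H$ has no eigenvalue in $I$.
\item[(b)] For all deterministic $a_N:V_N\to\C$ with $|a_N|\le1$, we have $\cP$-almost surely
\[
\lim_{\delta\downarrow0}\limsup_{N\to\infty}\frac1N\sum_{\substack{\lambda_j,\lambda_k\in I\\|\lambda_j-\lambda_k|\le\delta}}\big|\la\psi_j,(a_N-\la a_N\ra)\psi_k\ra\big|^2=0\,.
\]
\end{itemize}
In particular, \emph{(a)} implies \eqref{e:QEa}.
\end{thm}

\subsection{Consequences}
Any theorem on purely AC spectrum for the Anderson model now gives a theorem on eigenfunctions of approximating expanders.

Take first $\mathbb G=\T_q$. Let $\nu$ be the law of $\eps X$ with $X$ bounded, and let $I\subset(-2\sqrt q,2\sqrt q)$. Then \textbf{(AC)} holds for small $\eps$ by \cite{Klein}. We recover \cite[Theorems 1.1 and 1.2]{AS1}, now without any regularity of $\nu$, so that Bernoulli potentials are included.

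If $\nu$ is uniform on $[-\eps,\eps]$ with $\eps$ small, the whole spectrum is purely AC \cite[Theorem 1.3]{DS}. Hence \eqref{e:QE}, \eqref{e:QEa} and \eqref{e:wm} hold with the sums extended to \emph{all} eigenvalues. If $\nu$ is a centred Gaussian, the same reference gives \textbf{(AC)} on any $I\subset(-q-1,q+1)$ once the variance is small enough. This answers the question in \cite[Remark 1.4]{AS1} affirmatively.

For an example with many short cycles, take the Cartesian product of the $4$-cycle $C_4$ with graphs satisfying \textbf{(EXP)} and \textbf{(BST)}. The limit $\T_q\,\square\,C_4$ is vertex-transitive. Let $I\subset(-2\sqrt q+2,2\sqrt q-2)$ have positive length. When $W=0$, \eqref{e:QEa} fails for suitable bases, because the eigenfunctions $\psi\otimes(1,0,-1,0)$ all vanish on the same half of the graph; compare \cite{McK}. So point masses must be excluded from Theorem~\ref{t:main}. On the other hand, if $\nu$ is the law of $\eps X$ with $X$ bounded and not constant, then \textbf{(AC)} holds for small $\eps$ by \cite[Theorem 1.1]{KS}. Thus \eqref{e:QEa} holds for every small $\eps\ne0$: disorder restores quantum ergodicity.

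\begin{rem}
Assumption \textbf{(CUT)} is used only to obtain the ergodicity of the limit in Lemma~\ref{l:erg}. On the tori $(\Z/n\Z)^d$ it fails, but the limit is still ergodic when $K_N$ is the translation by a fixed $v\in\Z^d$, since it is then just an i.i.d.\ field on $\Z^d$. So \textbf{(AC)} implies \eqref{e:QE} for the correlations $\sum_x\overline{\psi_j(x)}\psi_j(x+v)$, provided $\nu$ is not a point mass. Condition \textbf{(AC)} is claimed in the preprint \cite{OAI} for $d\ge3$, weak uniform disorder and some interval of the spectrum. Nothing below depends on that claim.
\end{rem}

\begin{rem}
Theorem~\ref{t:tree} applies to almost every realization of the Anderson model. For limits that are trees of minimal degree at least $3$, the observables in \eqref{e:QE} may therefore depend on the potential. We do not prove this for general limits, and we do not prove Theorem~\ref{t:mix} for two-valued potentials. Our method gives no rate of convergence and does not exclude $o(N)$ exceptional eigenfunctions.
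\end{rem}

\section{Proof of the main results}

We first let $N\to\infty$ and form the time average $\oK$ of the limiting observable. Quantum ergodicity follows if $\oK$ acts as a scalar at almost every energy (Proposition~\ref{p:crit}). The averages over the future and over the past coincide, and they still coincide after the potential is resampled at finitely many sites. This forces $\oK$ to commute with the scattering operators of the resamplings (Proposition~\ref{p:hopf}). We then show that these operators act irreducibly at almost every energy (Proposition~\ref{p:irr}).

The comparison of past and future averages is modelled on Hopf's argument \cite{Hopf}, and we pass to mixing by a device of Babillot \cite{Bab}. Bounding the quantum variance by the Hilbert--Schmidt norm of a time average is standard, see \cite{ALM}. The combination of rank one perturbations with the non-vanishing of off-diagonal Green functions appears in the work of Jak\v si\'c and Last \cite{JL}.

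\medskip

Let $\mathscr G_*$ be the Polish space of isomorphism classes $[G,o,W,K]$, where $(G,o)$ is a connected rooted graph with degrees at most $D$, $W$ is a real potential and $K$ is an observable. Two classes are close if large balls around the roots are isomorphic, with close values of $W$ and $K$. Let $\IP_N$ be the law of $[G_N,x,W_N,K_N]$ with $x$ uniform in $V_N$. If $(G_N,W_N)$ converges, then $(\IP_N)$ is tight. Each limit point $\IP$ satisfies the mass transport principle
\begin{equation}\label{e:mtp}
\IE\sum_xF(o,x)=\IE\sum_xF(x,o)
\end{equation}
for Borel functions $F\ge0$ of the doubly rooted marked graph \cite{AL}.

As in \cite[Section 5]{AL}, let $\cM$ be the algebra of uniformly bounded operators $B$ on $\ell^2(G)$ such that $B(x,y)$ is a Borel function of the isomorphism class of $(G,W,K,x,y)$. Operators that agree almost surely are identified. By \eqref{e:mtp}, $\tau(B)=\IE B(o,o)$ is a trace on $\cM$. Let $L^2(\tau)$ be the completion of $\cM$ for $\|B\|_2^2=\tau(B^*B)$; it is a separable Hilbert space. Again by \eqref{e:mtp}, $\IE\sum_{d(o,x)\le r}\|B\delta_x\|^2\le C_r\|B\|_2^2$. Passing to rapidly convergent subsequences, we deduce:

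\medskip

\textbf{(S)} If $B_n\in\cM$ satisfy $\|B_n\|\le\kappa$ and converge in $L^2(\tau)$, then the limit belongs to $\cM$ and has norm at most $\kappa$. Along a deterministic subsequence, the convergence holds almost surely in the strong operator topology.

\medskip

Put $H=\cA_G+W$ and $P=\one_I(H)$. The maps $\alpha_t(B)=e^{itH}Be^{-itH}$ extend to a strongly continuous unitary group on $L^2(\tau)$. Let $\oK$ be the orthogonal projection of $K$ onto its invariant vectors. By von Neumann's ergodic theorem,
\begin{equation}\label{e:vN}
K_T:=\frac1T\int_0^T\alpha_t(K)\,\dd t\longrightarrow\oK\quad\text{in }L^2(\tau),\text{ both as }T\to+\infty\text{ and as }T\to-\infty\,.
\end{equation}
By \textbf{(S)}, $\oK\in\cM$, and almost surely $\oK$ commutes with all $e^{itH}$.

\begin{lem}\label{l:trace}
Suppose $\IP_N\to\IP$ along a subsequence. Let $B$ be a polynomial in $K$, $K_T$, their adjoints, and operators $h(H)$ with $h$ bounded, Borel and $\rho$-a.e.\ continuous. Let $B_N$ be the same expression on $G_N$. Then $\frac1N\Tr B_N\to\tau(B)$ along the subsequence.
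\end{lem}

\begin{proof}
Consider the Dyson series, written here for $t>0$:
\begin{equation}\label{e:dyson}
e^{itH}=\sum_{n\ge0}i^n\int_{s_0+\dots+s_n=t,\ s_k\ge0}e^{is_0W}\cA_Ge^{is_1W}\cdots\cA_Ge^{is_nW}\,\dd s_1\cdots\dd s_n\,.
\end{equation}
The $n$-th term has norm at most $(Dt)^n/n!$ and range at most $n$. Its entries depend continuously on the potential within distance $n$. Hence $B(o,o)$ is bounded and continuous on $\mathscr G_*$ if each $h$ is an exponential $e^{it\,\cdot}$. By Fourier inversion and uniform approximation, we may also allow $h\in C_0(\R)$. The lemma follows in these cases, and the empirical eigenvalue distributions converge weakly to $\rho$.

For general $h$, choose $\tilde h\in C_0(\R)$ with $\|\tilde h\|_\infty\le\|h\|_\infty$ and $\int|h-\tilde h|^2\dd\rho$ small. This integral is the limit of $\frac1N\|(h-\tilde h)(H_N)\|_{HS}^2$, so we conclude by Cauchy--Schwarz.
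\end{proof}

\begin{lem}\label{l:erg}
Under \emph{\textbf{(CUT)}}, every limit point $\IP$ is ergodic: a Borel event that does not depend on the root has probability $0$ or $1$.
\end{lem}

\begin{proof}
Suppose such an event $E$ has probability $p\in(0,1)$. Given $\eps>0$, choose a continuous $u:\mathscr G_*\to[0,1]$ with $\IE|u-\one_E|<\eps$. Write $u(x)$ for its value with the root at $x$, and $u_N(x)$ for this value on $G_N$. By \eqref{e:mtp}, $\IE\sum_{y\sim o}|u(o)-u(y)|\le2D\eps$. So for large $N$ in the subsequence,
\[
\int_0^1|\partial\{u_N>s\}|\,\dd s=\sum_{\text{edges }xy}|u_N(x)-u_N(y)|\le2D\eps N\,,
\]
where $\partial$ denotes the edge boundary. Thus for some $s\in[\frac13,\frac23]$, the set $\Lambda=\{u_N>s\}$ has $|\partial\Lambda|\le6D\eps N$. Moreover $\IP(u>\frac23)\ge p-3\eps$ and $\IP(u<\frac13)\ge1-p-3\eps$. These events are open, so $\big||\Lambda|/N-p\big|\le4\eps$ for large $N$. For small $\eps$ this contradicts \textbf{(CUT)}.
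\end{proof}

The next lemma is a variant of \cite[Proposition 2.1]{AS1}.

\begin{lem}\label{l:lln}
For the Anderson model with deterministic observables, the following holds $\cP$-almost surely. Along any subsequence on which $(G_N,K_N)$ converges, $\IP_N$ and $\cE\IP_N$ converge to the same law $\IP$. Under $\IP$, conditionally on $(G,o,K)$, the potential is i.i.d.\ with law $\nu$.
\end{lem}

\begin{proof}
Weak convergence on $\mathscr G_*$ is determined by countably many bounded continuous functions $u$, each depending on a ball of fixed radius. Changing one value of $W_N$ changes $\int u\,\dd\IP_N$ by $O(1/N)$. McDiarmid's inequality bounds the probability of a deviation $\eps$ from the mean by $2e^{-c_u\eps^2N}$. By Borel--Cantelli, $\int u\,\dd\IP_N-\cE\int u\,\dd\IP_N\to0$ almost surely for all these $u$, along the full sequence. Finally, the integral of $u$ over an i.i.d.\ potential is a continuous function of $[G,o,K]$. This identifies the limit of $\cE\IP_N$.
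\end{proof}

The space of classes $[G,o,K]$ is compact, so Lemma~\ref{l:lln} describes all limit points of $(\IP_N)$. Under \textbf{(BS)}, it also shows that $(G_N,W_N)$ converges almost surely.

\medskip

We now recall three classical facts. Fix a connected graph of bounded degree and a real potential such that $H$ is purely AC in $I$. Scalar products are linear in the second variable.

\medskip

\textbf{(F1)} For a.e.\ $\lambda$ and all $x,y$, the limit $\cG^\lambda(x,y)=\lim_{\eta\downarrow0}\cG^{\lambda+i\eta}(x,y)$ exists and is finite and \emph{nonzero}. Indeed, the spectral measure $\mu_{xy}(J)=\la\delta_x,\one_J(H)\delta_y\ra$ is real. It is nonzero because its moment of order $d(x,y)$ counts the geodesics from $x$ to $y$. Its Stieltjes transform is thus a nonzero function of bounded type in the upper half-plane, and such a function has finite nonzero boundary values a.e. The matrix $\cG^\lambda$ is symmetric, $\Im\cG^\lambda$ is positive semidefinite, and $(H-\lambda)\cG^\lambda=\cG^\lambda(H-\lambda)=1$ entrywise.

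\medskip

\textbf{(F2)} The spectral theorem gives $\operatorname{Ran}P\cong\int_I^\oplus\fh_\lambda\,\dd\lambda$, with $H$ acting on $\fh_\lambda$ as multiplication by $\lambda$. Let $\phi_x=\phi_x(\lambda)$ represent $P\delta_x$. For a.e.\ $\lambda\in I$, these vectors span a dense subspace of $\fh_\lambda$, and
\[
\la\phi_x,\phi_y\ra=\pi^{-1}\Im\cG^\lambda(x,y)\in\R\,.
\]
A bounded operator $B$ commuting with all $e^{itH}$ acts on $\operatorname{Ran}P$ through operators $B(\lambda)$ on the fibres $\fh_\lambda$.

\medskip

\textbf{(F3)} (See \cite[Chapters 5--7]{Yaf}.) Let $H'=H+U$, with $U$ self-adjoint of finite rank. The strong limits $\Omega_\pm=\lim_{t\to\pm\infty}e^{itH'}e^{-itH}P$ exist. They intertwine $H$ and $H'$, and map $\operatorname{Ran}P$ isometrically onto the AC subspace of $H'$ in $I$. The scattering operator $S_U=\Omega_+^*\Omega_-$ is unitary on $\operatorname{Ran}P$ and commutes with $H$. If $U$ is a potential with finite support $F$, let $\cG_F^\lambda$ be the $F\times F$ block of $\cG^\lambda$, and view $U$ as a diagonal $F\times F$ matrix. Then for a.e.\ $\lambda\in I$ we have $\Delta_U(\lambda):=\det(1+U\cG_F^\lambda)\ne0$ and
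\begin{equation}\label{e:S}
S_U(\lambda)=1-2\pi i\sum_{x,y\in F}(U^{-1}+\cG_F^\lambda)^{-1}(x,y)\,|\phi_x\ra\la\phi_y|\,.
\end{equation}

\medskip

We can now state the criterion for quantum ergodicity.

\begin{prp}\label{p:crit}
Suppose that $(G_N,W_N)$ converges and that \emph{\textbf{(CUT)}} and \emph{\textbf{(AC)}} hold. Suppose that for every limit point $\IP$ of $(\IP_N)$, almost surely, $\oK(\lambda)$ is a scalar for a.e.\ $\lambda\in I$. Then \eqref{e:QE} holds. Moreover, along any subsequence on which $\IP_N\to\IP$,
\begin{equation}\label{e:diag}
\frac1N\sum_{\lambda_j\in I}|\la\psi_j,K_N\psi_j\ra|^2\longrightarrow\|\oK P\|_2^2\,.
\end{equation}
\end{prp}

\begin{proof}
We work along such a subsequence. We first show that the scalar is not random. Consider the limits
\[
\lim_{\eta\downarrow0}\frac{(\oK\Im\cG^{\lambda+i\eta})(x,x)}{\Im\cG^{\lambda+i\eta}(x,x)}
\]
at the vertices $x$ with $0<\Im\cG^\lambda(x,x)<\infty$. If there are such vertices, and the limits exist and have a common value of modulus at most $\kappa$, call this value $b(\lambda)$. Otherwise put $b(\lambda)=0$. Then $b$ is jointly Borel in $\lambda$ and the marked graph, and does not depend on the root. By Fatou's theorem on Poisson integrals, almost surely $\oK(\lambda)=b(\lambda)$ on $\fh_\lambda$ for a.e.\ $\lambda\in I$. By Lemma~\ref{l:erg}, for each $\lambda$ we have $b(\lambda)=f(\lambda):=\IE b(\lambda)$ almost surely. Fubini's theorem gives $\oK P=f(H)P$.

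Let $h$ be bounded and continuous. Time averaging does not change $\la\psi_j,K_N\psi_j\ra$, so
\[
\frac1N\sum_{\lambda_j\in I}|\la\psi_j,K_N\psi_j\ra-h(\lambda_j)|^2\le\frac1N\big\|\big((K_N)_T-h(H_N)\big)\one_I(H_N)\big\|_{HS}^2\,.
\]
Since \textbf{(AC)} gives $\rho(\partial I)=0$, Lemma~\ref{l:trace} applies to the right side. Letting $N\to\infty$ and then $T\to\infty$, we get
\begin{equation}\label{e:var}
\limsup_N\frac1N\sum_{\lambda_j\in I}|\la\psi_j,K_N\psi_j\ra-h(\lambda_j)|^2\le\int_I|f-h|^2\,\dd\rho\,.
\end{equation}
Letting $h\to f$ in $L^2(I,\rho)$ proves \eqref{e:diag}.

Next put $k_\eta(\lambda)=\pi^{-1}\tau(K\Im\cG^{\lambda+i\eta})$, $\rho_\eta(\lambda)=\pi^{-1}\tau(\Im\cG^{\lambda+i\eta})>0$ and $f_\eta=k_\eta/\rho_\eta$. Then $|f_\eta|\le\kappa$. For fixed $\eta$, the two traces in $\la K_N\ra_{\lambda+i\eta}$, divided by $N$, converge by Lemma~\ref{l:trace} and are Lipschitz in $\lambda$ uniformly in $N$. Hence $\la K_N\ra_{\lambda+i\eta}\to f_\eta(\lambda)$ uniformly on $I$.

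It remains to bound $f_\eta-f$ independently of the subsequence. Let $k_0$ and $\rho_0$ be the densities on $I$ of the measures $J\mapsto\tau(K\one_J(H))$ and $\rho$. Since $\one_J(H)$ is invariant under $\alpha_t$, we have $\tau(K\one_J(H))=\tau(\oK\one_J(H))$, so $k_0=f\rho_0$. The norms of $k_\eta-k_0$ and $\rho_\eta-\rho_0$ in $L^1(I)$ are both at most
\[
e(\eta)=\IE\sum_{d(o,y)\le R}\frac1\pi\int_I\big|\Im\cG^{\lambda+i\eta}(y,o)-\Im\cG^\lambda(y,o)\big|\,\dd\lambda\,.
\]
Each summand is at most $2$. It tends to $0$ almost surely, because $\mu_{yo}$ is AC on the closed set $I$, so that its Poisson integral converges to its density in $L^1(I)$. Thus $e(\eta)\to0$. From $(f_\eta-f)\rho_0=f_\eta(\rho_0-\rho_\eta)+(k_\eta-k_0)$ we obtain
\[
\int_I|f_\eta-f|^2\,\dd\rho\le2\kappa(\kappa+1)\,e(\eta)\,.
\]
The right side depends only on the limit of $(G_N,W_N)$. By \eqref{e:var} with $h=f_\eta$, it therefore bounds the $\limsup$ in \eqref{e:QE} along the full sequence.
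\end{proof}

We come to the Hopf argument. Call $L\in\cM$ a \emph{two-sided limit} of $K$ if there are probability measures $m_n^+$ and $m_n^-$ on $\R$, whose mass escapes to $+\infty$ and $-\infty$ respectively, such that
\begin{equation}\label{e:two}
\int\alpha_t(K)\,\dd m_n^\pm(t)\longrightarrow L\quad\text{in }L^2(\tau)\text{ for both signs.}
\end{equation}
By \eqref{e:vN}, $\oK$ is a two-sided limit. Given countable sets $\cU_x\subset\R$ containing $0$, call a potential $U$ \emph{admissible} if it has finite support and $U(x)\in\cU_x$ for all $x$. There are countably many admissible potentials.

\begin{prp}\label{p:hopf}
Let $\IP$ be as in Lemma~\ref{l:lln}, assume \emph{\textbf{(AC)}}, and let $L$ be a two-sided limit of $K$. Almost surely, there are sets $\cU_x$ as above, with $|\cU_x|\ge\min(3,|\supp\nu|)$, such that for every admissible $U$, the operator $H+U$ is purely AC in $I$ and $PLP$ commutes with $S_U$.
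\end{prp}

\begin{proof}
By \textbf{(S)}, after passing to a subsequence we may assume that both limits in \eqref{e:two} hold strongly, almost surely. Call $(G,W,K)$ \emph{typical} if they do hold strongly and $H$ is purely AC in $I$.

Enumerate the vertices of $(G,o,K)$ measurably. Conditionally on $(G,o,K)$, draw independent i.i.d.\ potentials $W^{(0)}=W,W^{(1)},W^{(2)},\dots$ For any finitely supported sequence $(n_x)$ of nonnegative integers, the potential $x\mapsto W^{(n_x)}(x)$ has the same conditional law as $W$. So almost surely all of these countably many potentials give typical triples, with the same $K$. Put $\cU_x=\{W^{(n)}(x)-W(x):n\ge0\}$. Almost surely these sets have the required size.

Let $U$ be admissible, $H'=H+U$, and let $L'$ be the value of $L$ on the typical triple $(G,W+U,K)$. For $u\in\operatorname{Ran}P$, we have $\|e^{-itH'}\Omega_\pm u-e^{-itH}u\|\to0$ as $t\to\pm\infty$. Hence, for $u,v\in\operatorname{Ran}P$,
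\[
\la\Omega_\pm u,e^{itH'}Ke^{-itH'}\Omega_\pm v\ra-\la u,e^{itH}Ke^{-itH}v\ra\longrightarrow0\qquad(t\to\pm\infty)\,.
\]
Integrating against $m_n^\pm$ and letting $n\to\infty$ gives
\[
\Omega_+^*L'\Omega_+=PLP=\Omega_-^*L'\Omega_-\,.
\]
Since $\Omega_+\Omega_+^*=\Omega_-\Omega_-^*$ is the projection onto the common range of $\Omega_\pm$, it follows that $S_U\,PLP=\Omega_+^*L'\Omega_-=PLP\,S_U$.
\end{proof}

The next statement is deterministic and holds on any connected graph of bounded degree.

\begin{prp}\label{p:irr}
Suppose that $H+U$ is purely AC in $I$ for every admissible $U$.
\begin{itemize}
\item[(i)] If $|\cU_x|\ge2$ for all $x$, then for a.e.\ $\lambda\in I$, any bounded operator on $\fh_\lambda$ commuting with $S_U(\lambda)$ for all admissible $U$ is a scalar.
\item[(ii)] If $|\cU_x|\ge3$ for all $x$, then any bounded operator on $\operatorname{Ran}P$ commuting with $S_U$ for all admissible $U$ commutes with all $e^{itH}$.
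\end{itemize}
\end{prp}

\begin{proof}
Let $\Sigma\subset I$ be a Borel set of full measure on which the conclusions of \textbf{(F1)}--\textbf{(F3)} hold for all admissible $U$, and \textbf{(F1)} also holds for every $H+U$.

(i) Let $\lambda\in\Sigma$ and let $B$ commute with all $S_U(\lambda)$. Taking $U$ supported at $x$ in \eqref{e:S}, we see that $B$ commutes with $|\phi_x\ra\la\phi_x|$. So if $\phi_x\ne0$, there is $b_x\in\C$ with $B\phi_x=b_x\phi_x$ and $B^*\phi_x=\overline{b_x}\phi_x$.

Let $x\ne y$ with $\phi_x,\phi_y\ne0$, and take $U$ with support $F=\{x,y\}$. Both off-diagonal entries of $(U^{-1}+\cG_F^\lambda)^{-1}$ equal $-\cG^\lambda(x,y)/\det(U^{-1}+\cG_F^\lambda)$, which is nonzero by \textbf{(F1)}. Hence $B$ commutes with $M=|\phi_x\ra\la\phi_y|+|\phi_y\ra\la\phi_x|$. If $b_x\ne b_y$, then $\phi_x\perp\phi_y$ and $M\phi_x=\|\phi_x\|^2\phi_y$. This is impossible, as $M$ preserves the eigenspaces of $B$. So all $b_x$ are equal, and $B$ is a scalar by \textbf{(F2)}.

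(ii) We first show that the scattering matrices determine the energy. More precisely, let $\lambda,\lambda'\in\Sigma$ satisfy $\fh_\lambda\ne0$ and
\begin{equation}\label{e:samedet}
\det S_U(\lambda)=\det S_U(\lambda')\quad\text{for all admissible }U\,.
\end{equation}
We claim that $\lambda=\lambda'$.

By \eqref{e:S} and \textbf{(F2)}, $\det S_U=\det\big(1-2i(U^{-1}+\cG_F)^{-1}\Im\cG_F\big)=\overline{\Delta_U}/\Delta_U$. Let $\cG_{[U]}$ be the Green function of $H+U$. The rank one formulas read
\begin{equation}\label{e:rk1}
\begin{gathered}
\Delta_{U+s\delta_y}=\Delta_U\,\big(1+s\,\cG_{[U]}(y,y)\big)\,,\\
\cG_{[U+s\delta_y]}(v,w)=\cG_{[U]}(v,w)-\frac{s\,\cG_{[U]}(v,y)\,\cG_{[U]}(y,w)}{1+s\,\cG_{[U]}(y,y)}\,.
\end{gathered}
\end{equation}
Fix an admissible $U$ and a vertex $x$, and put $g=\cG_{[U]}^\lambda(x,x)$, $g'=\cG_{[U]}^{\lambda'}(x,x)$. There are two distinct $s\ne0$ such that $U+s\delta_x$ is admissible. For both, \eqref{e:samedet} and \eqref{e:rk1} show that $(1+s\bar g)(1+sg')$ is real, that is,
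\[
\Im g'-\Im g+s\,\Im(\bar gg')=0\,.
\]
Thus $\Im g=\Im g'$ and $\Im(\bar gg')=0$. So, for every $U$ and $x$,
\begin{equation}\label{e:alt}
\text{either } g=g',\text{ or } g\text{ and }g'\text{ are both real.}
\end{equation}

Suppose both are real. The matrix $\cG_{[U]}^\lambda$ is not real: otherwise, removing $U$ site by site in \eqref{e:rk1}, we would find that $\cG^\lambda$ is real, so $\fh_\lambda=0$. As its imaginary part is positive semidefinite, some diagonal entry $z=\cG_{[U]}^\lambda(y,y)$ is not real. By \eqref{e:alt}, also $z=\cG_{[U]}^{\lambda'}(y,y)$. Since $\Im g=\Im g'=0$, positivity shows that $c=\cG_{[U]}^\lambda(x,y)$ and $c'=\cG_{[U]}^{\lambda'}(x,y)$ are real, and $c\ne0$ by \textbf{(F1)}. Choose $s\ne0$ with $U+s\delta_y$ admissible, and put $\zeta=s/(1+sz)\notin\R$. Then $\cG_{[U+s\delta_y]}^\lambda(x,x)=g-\zeta c^2$ is not real. By \eqref{e:alt} it equals $g'-\zeta c'^2$. Comparing imaginary parts gives $c^2=c'^2$. So $g=g'$ in this case too.

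By \eqref{e:rk1} and induction on the support, we get $\Delta_U(\lambda)=\Delta_U(\lambda')$ for all admissible $U$. Since
\[
\Delta_U=\sum_{F\subset\supp U}\ \det\cG_F\prod_{x\in F}U(x)\,,
\]
a second induction shows that $\cG^\lambda$ and $\cG^{\lambda'}$ have the same principal minors. Both matrices are symmetric and have no zero entry. The minors of orders one and two give $\cG^{\lambda'}(x,y)=\varsigma_{xy}\cG^\lambda(x,y)$, with $\varsigma_{xy}=\pm1$ and $\varsigma_{xx}=1$. Those of order three give $\varsigma_{xy}=\varsigma_{ox}\varsigma_{oy}$, where $o$ is any fixed vertex. Hence $\cG^{\lambda'}=C\cG^\lambda C$ with $C=\operatorname{diag}(\varsigma_{ox})$, and so $(CHC-\lambda')\cG^\lambda=1$. Multiply on the right by $H-\lambda$; all the sums involved are finite. We obtain $CHC-\lambda'=H-\lambda$. Any diagonal entry gives $\lambda=\lambda'$, as claimed.

Now let $\mathcal S$ be the countable group generated by the $S_U$, and $\mathcal B$ the von Neumann algebra on $\operatorname{Ran}P$ that it generates. Fix $x$. Let $Q_x$ be the projection whose fibre is the orthogonal projection onto $\C\phi_x(\lambda)$. It is the range projection of $S_U-1$ for $U$ supported at $x$, so $Q_x\in\mathcal B$. Put $\Sigma_x=\{\lambda\in\Sigma:\phi_x(\lambda)\ne0\}$ and $\hat\phi=\phi_x/\|\phi_x\|$. Then $\operatorname{Ran}Q_x\cong L^2(\Sigma_x)$, and for $w\in\mathcal S$ the operator $Q_xwQ_x$ is multiplication by $\chi_w(\lambda)=\la\hat\phi(\lambda),w(\lambda)\hat\phi(\lambda)\ra$. Discarding a null set, we may assume that these functions are Borel and that $w\mapsto w(\lambda)$ is a unitary representation for each $\lambda\in\Sigma_x$.

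The functions $\chi_w$ separate the points of $\Sigma_x$. Indeed, the representations are irreducible by (i), so $\hat\phi$ is cyclic. If $\chi_w(\lambda)=\chi_w(\lambda')$ for all $w$, the map $w(\lambda)\hat\phi(\lambda)\mapsto w(\lambda')\hat\phi(\lambda')$ therefore extends to a unitary equivalence. This implies \eqref{e:samedet}, so $\lambda=\lambda'$.

A countable separating family of Borel functions generates the Borel $\sigma$-algebra of $\Sigma_x$, by the Lusin--Souslin theorem. Thus $Q_x\mathcal BQ_x$ contains all of $L^\infty(\Sigma_x)$, and in particular $e^{itH}Q_x\in\mathcal B$. An operator $B$ commuting with the unitaries $S_U$ commutes with $\mathcal B$, so
\[
Be^{itH}Q_x=e^{itH}Q_xB=e^{itH}BQ_x\,.
\]
Since $\operatorname{Ran}Q_x$ contains $P\delta_x$ and $x$ is arbitrary, (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We work on the event of Lemma~\ref{l:lln}. For any limit point $\IP$, Proposition~\ref{p:hopf} with $L=\oK$ shows that almost surely $\oK(\lambda)$ commutes with all admissible $S_U(\lambda)$, for a.e.\ $\lambda\in I$. By Proposition~\ref{p:irr}(i) it is a scalar. Proposition~\ref{p:crit} gives \eqref{e:QE}.

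Fix $\eta>0$. By Lemma~\ref{l:lln} and the continuity established in the proof of Lemma~\ref{l:trace}, replacing the two traces in $\la K_N\ra_{\lambda+i\eta}$ by their expectations changes the ratio by $o(1)$, uniformly in $\lambda\in I$. Suppose $\mathbb G$ is a fixed vertex-transitive graph. Insert \eqref{e:dyson} into $g_N^\gamma=i\int_0^\infty e^{it\gamma}e^{-itH_N}\dd t$. If the ball of radius $r$ around $x$ is isomorphic to that of $\mathbb G$ and $d(x,y)\le R$, we see that $\cE g_N^\gamma(x,y)$ differs from the corresponding entry of $\IE\cG^\gamma$ by an error tending to $0$ as $r\to\infty$, uniformly in $N$, $x$ and $\lambda$. For each $r$, all but $o(N)$ vertices $x$ have this property. So, up to $o(1)$, the average $\la K_N\ra_\gamma$ equals $\la a_N\ra$ if $K_N=a_N$, and equals \eqref{e:treeav} if $\mathbb G=\T_q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mix}]
Pass to a subsequence on which $\sigma_N\to\sigma$ and $\IP_N\to\IP$. Put $K_0=P(K-\oK)P$. The map $B\mapsto PBP$ is an orthogonal projection of $L^2(\tau)$ commuting with $\alpha_t$, so $K_0$ is orthogonal to the invariant vectors. By Lemma~\ref{l:trace} and \eqref{e:diag},
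\[
\int e^{it\theta}\dd\sigma(\theta)=\la PKP,\alpha_t(PKP)\ra_{L^2(\tau)}-\|\oK P\|_2^2=\la K_0,\alpha_t(K_0)\ra_{L^2(\tau)}\,.
\]
The unit ball of operators on $L^2(\tau)$ is compact and metrizable for the weak operator topology. So it suffices to show that $\Psi K_0=0$ whenever $t_n\to+\infty$ and $\alpha_{t_n}\to\Psi$ in this topology.

We argue as in \cite{Bab}. Since $\lim_n\lim_k\alpha_{t_k-t_n}=\Psi^*\Psi$, there are $s_n\to+\infty$ with $\alpha_{s_n}\to\Psi^*\Psi$. Taking adjoints, $\alpha_{-s_n}\to\Psi^*\Psi$ as well. By Mazur's lemma, applied to the tails of the two sequences $\alpha_{\pm s_n}(K)$, the element $L=\Psi^*\Psi K$ is a two-sided limit of $K$. By Propositions~\ref{p:hopf} and~\ref{p:irr}(ii), $PLP$ is invariant under $\alpha_t$. Hence so is $\Psi^*\Psi K_0=PLP-\oK P$, and
\[
\|\Psi K_0\|_2^2=\la K_0,\Psi^*\Psi K_0\ra_{L^2(\tau)}=0\,.
\]

By Wiener's theorem, $\sigma$ has no atoms. If \eqref{e:wm} failed, we could find a subsequence on which $\sigma_N\to\sigma$, $\theta_N\to\theta$ and $\sigma_N([\theta_N-\delta_N,\theta_N+\delta_N])\ge c>0$. Then $\sigma(\{\theta\})\ge c$, a contradiction.
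\end{proof}

For a deterministic potential there is nothing to resample. On a tree we can instead record on which side of an edge a wave escapes. The resulting asymptotic projections are analogous to those of Davies and Simon \cite{DaS} on the line.

\begin{proof}[Proof of Theorem~\ref{t:tree}]
We check the hypothesis of Proposition~\ref{p:crit}. By \textbf{(S)}, we may consider a realization in which $H$ is purely AC in $I$ and both limits in \eqref{e:vN} hold strongly along subsequences.

Given an edge $xy$, let $\Pi$ be multiplication by the indicator of the half-tree that contains $y$ once the edge is deleted. Let $H'$ be $H$ with this edge deleted. It commutes with $\Pi$ and is a rank two perturbation of $H$. By \textbf{(F3)}, the strong limits
\[
\Pi^\pm=\lim_{t\to\pm\infty}e^{itH}\Pi e^{-itH}P=\Omega_\pm^*\Pi\,\Omega_\pm
\]
exist. They are orthogonal projections in $\operatorname{Ran}P$ and commute with $H$. Disjoint half-trees give mutually orthogonal projections $\Pi^+$.

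Let $u,v\in\operatorname{Ran}P$. As $t\to\pm\infty$,
\[
\la u,[\Pi^\pm,\alpha_t(K)]v\ra=\la e^{-itH}u,[\Pi,K]e^{-itH}v\ra+o(1)\longrightarrow0\,,
\]
because $[\Pi,K]$ has finite rank and $e^{-itH}v\to0$ weakly. So $\oK$ commutes with both $\Pi^+$ and $\Pi^-$. Next, $[H,\Pi]=|\delta_x\ra\la\delta_y|-|\delta_y\ra\la\delta_x|$, and
\[
\la u,(\Pi^+-\Pi^-)v\ra=i\int_\R\la e^{-itH}u,[H,\Pi]e^{-itH}v\ra\,\dd t\,.
\]
Here $\la\delta_y,e^{-itH}v\ra=\int_Ie^{-it\lambda}\la\phi_y,v(\lambda)\ra\dd\lambda$. Applying Plancherel's theorem to the dense set of $u,v$ with bounded fibre norms, we find that for a.e.\ $\lambda$,
\begin{equation}\label{e:J}
\Pi^+(\lambda)-\Pi^-(\lambda)=2\pi i\,J_{xy}\,,\qquad J_{xy}=|\phi_x\ra\la\phi_y|-|\phi_y\ra\la\phi_x|\,.
\end{equation}
Thus for a.e.\ $\lambda\in I$, the operator $B=\oK(\lambda)$ commutes with $J_{xy}$ for every edge. Fix such a $\lambda$, outside the null sets above, with $\fh_\lambda\ne0$.

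No $\phi_x$ vanishes. Indeed, for an edge $xy$ of a tree, the Schur complement formula shows that the inverse of $\cG_{\{x,y\}}$ has off-diagonal entry $1$. Hence
\[
\cG^\lambda(x,x)\,\cG^\lambda(y,y)=\cG^\lambda(x,y)^2-\cG^\lambda(x,y)\,.
\]
If $\phi_x=0$, then $\cG^\lambda(x,x)$ and $\cG^\lambda(x,y)$ are real and nonzero. So $\cG^\lambda(y,y)$ is real, and $\phi_y=0$. By connectedness we would get $\fh_\lambda=0$.

It now suffices to find one $\phi_x$ that is an eigenvector of $B$. Indeed, for $y\sim x$, the vector $J_{xy}\phi_x=\la\phi_y,\phi_x\ra\phi_x-\|\phi_x\|^2\phi_y$ then lies in the same eigenspace. So does $\phi_y$, and by connectedness $B$ is a scalar.

If $\dim\fh_\lambda=1$ there is nothing to prove. Call an edge $xy$ \emph{active} if $\phi_x,\phi_y$ are linearly independent, that is, if $\det\Im\cG^\lambda_{\{x,y\}}>0$. Active edges exist when $\dim\fh_\lambda\ge2$. For such an edge, the plane $E_{xy}$ spanned by $\phi_x,\phi_y$ is the range of $J_{xy}$, so it is invariant under $B$. If $\dim\fh_\lambda\ge3$, there is an edge $vw$ with $\phi_v\in E_{xy}$ and $\phi_w\notin E_{xy}$. This edge is active, and $E_{xy}\cap E_{vw}=\C\phi_v$ is invariant under $B$, as required.

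It remains to exclude $\dim\fh_\lambda=2$. In this case, consider either half-tree of an active edge. By \eqref{e:J}, the projections $\Pi^\pm(\lambda)$ are distinct. They have equal rank since $\Tr J_{xy}=0$, so $\Pi^+(\lambda)\ne0$. Hence active edges cannot cut off three disjoint half-trees. The smallest subtree $Z_\lambda$ containing all active edges therefore has no vertex of degree three or more: it is a nonempty path, finite or infinite.

For fixed $\lambda$, the event that $Z_\lambda$ is a nonempty path has probability zero. To see this, on that event let each vertex send a unit mass to the nearest vertex of $Z_\lambda$. All degrees in the tree are at least $3$, so the vertices of $Z_\lambda$ receive infinite mass, while the others receive none. The expected mass received by the root is thus $0$ or $\infty$. By \eqref{e:mtp} it equals the probability of the event, which must be $0$. Fubini's theorem completes the proof.
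\end{proof}

The last theorem uses the radial symmetry of $\T_q$ in place of scattering theory.

\begin{proof}[Proof of Theorem~\ref{t:iff}]
Let $K_N$ be multiplication by $a_N^0=(a_N-\la a_N\ra)/2$. Define $\tilde\sigma_N$ like $\sigma_N$, but including the terms $j=k$. By compactness, the limit in (b) vanishes if and only if no limit point $\tilde\sigma$ of $(\tilde\sigma_N)$ has an atom at $0$.

On the event of Lemma~\ref{l:lln}, pass to a subsequence on which $\tilde\sigma_N\to\tilde\sigma$ and $\IP_N\to\IP$. The limiting observable is a function $a$ on $\T_q$. Conditionally on $a$ the potential is i.i.d., so the conditional expectation of $|(Pe^{itH})(o,y)|^2$ depends only on $d(o,y)$. Let $\mathsf S_r$ be the sphere of radius $r$ around $o$. Lemma~\ref{l:trace} gives
\begin{equation}\label{e:radial}
\int e^{it\theta}\dd\tilde\sigma(\theta)=\IE\sum_y\overline{a(o)}\,a(y)\,|(Pe^{itH})(o,y)|^2=\sum_{r\ge0}c_r\,p_t(r)\,,
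\end{equation}
where
\[
c_r=\frac1{|\mathsf S_r|}\,\IE\sum_{y\in \mathsf S_r}\overline{a(o)}\,a(y)\,,\qquad p_t(r)=\IE\sum_{y\in \mathsf S_r}|(Pe^{itH})(o,y)|^2\,,\qquad\sum_rp_t(r)\le1\,.
\]

Averaging over spheres of radius $r$ is the operator $\Phi_r(\cA_{\T_q})$, where $\Phi_0=1$, $\Phi_1(s)=s/(q+1)$ and $q\Phi_{r+1}=s\Phi_r-\Phi_{r-1}$. Hence $c_r=\lim_N\frac1N\la a_N^0,\Phi_r(\cA_{G_N})a_N^0\ra$. For real $|s|<q+1$, both roots of $qz^2-sz+1$ lie in the open unit disc. So $\Phi_r\to0$ uniformly on compact subsets of $(-q-1,q+1)$, and \textbf{(EXP)} gives $c_r\to0$.

By Wiener's theorem,
\[
\lim_{T\to\infty}\frac1T\int_0^Tp_t(r)\,\dd t=p(r):=\IE\sum_{y\in \mathsf S_r}\sum_{\lambda\in I}|\mu_{oy}(\{\lambda\})|^2\,.
\]
Since $c_r\to0$, the series in \eqref{e:radial} converges uniformly in $t$. Averaging over $t$ yields
\[
\tilde\sigma(\{0\})=\sum_{r\ge0}c_r\,p(r)\,.
\]
If (a) holds, all $p(r)$ vanish, and (b) follows.

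If (a) fails, then with positive probability some $\mu_{xx}$ has an atom in $I$. By homogeneity, $p(0)>0$. Let $(a_N)$ be a fixed typical realization of independent uniform signs. Lemma~\ref{l:lln}, applied to the signs in place of the potential, gives $\la a_N\ra\to0$, $c_0=\frac14$, and $c_r=0$ for $r\ge1$. Thus $\tilde\sigma(\{0\})=p(0)/4>0$, and (b) fails.
\end{proof}

\end{document}
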